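\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hb}{\overline H}
\newcommand{\KMW}{K^{MW}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\map}{map}

\begin{document}

\title{The third Milnor-Witt stem over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

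\begin{abstract}
We compute the third Milnor-Witt stem of the motivic sphere spectrum over
every field of characteristic different from $2$, without completion.
At the prime $2$, it has a submodule given by explicit generators and
relations over Milnor-Witt $K$-theory. The quotient has three explicit
layers, which vanish in topological stems at least $3$. We also express all
completed Milnor-Witt stems of an extension field of $\R$ in terms of those
of $\R$. The main tool is a theorem that transports vanishing of homotopy
groups from $\C$ to an arbitrary field.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic different from $2$, and let $\pi_{s,w}$
be the homotopy groups of the motivic sphere spectrum $\Sph$ over $F$.
Everything is localized at $2$, except in Proposition \ref{prop:odd-primes}.
We call $s$ the \emph{stem} and $s-w$ the \emph{Milnor-Witt degree}.
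The $k$th \emph{Milnor-Witt stem} is $\Pi_k=\bigoplus_s\pi_{s,s-k}$.

Morel \cite{Mo12} showed that $\Pi_k$ vanishes for $k<0$ and that $\Pi_0$ is
the Milnor-Witt $K$-theory $\KMW_*(F)$. R\"ondigs, Spitzweck and
{\O}stv{\ae}r described $\Pi_1$ and $\Pi_2$ over all such fields
\cite{RSO1,RSO2}. Dugger and Isaksen \cite{DI} computed a completion of
$\Pi_0,\dots,\Pi_3$ over $\R$, and they raised the question of other base
fields. Belmont and Isaksen \cite{BI} carried the real computation through
$\Pi_{11}$.

Our aim is to compute $\Pi_3$ for every $F$. There are three steps.
\begin{enumerate}
\item Extract a presentation from the real computation, and lift it to $\Z[1/2]$.
\item Determine the further relations that appear over $F$.
\item Identify the part of $\Pi_3$ that the generators miss.
\end{enumerate}

\subsection{The third Milnor-Witt stem}
The group $\KMW_n(F)$ lies in stem $-n$. Put $\rho=[-1]$ and
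$\omega=2+\rho\eta$, so that $\omega\rho=\omega\eta=0$. Write
$k_n=K^M_n(F)/2$, and write ${}_{\rho^2}k_n$ for the kernel of
$\rho^2\colon k_n\to k_{n+2}$.

\begin{defn}\label{defn:D}
The graded $\KMW_*(F)$-module $D(F)$ has generators $a$, $b$, $\sigma$, $e$
in stems $3$, $6$, $7$, $8$, and relations
\[
\begin{array}{llll}
\eta a=\rho^2 b, & \eta b=\rho e, & \eta^3\sigma=\eta^2e, & \rho^6b=0,\\[2pt]
\omega^3a=\rho^6\eta e,\quad & \omega b=0,\quad &
\omega^4\sigma=\rho^3\eta^2e,\quad & \omega e=0.
\end{array}
\]
\end{defn}

Both $\omega$ and $\eta$ kill $\rho^4a$, so $y\rho^4a$ makes sense for $y$ in
$k_*$. For $x$ in $H^{n,n+4}(F;\Z_{(2)})$, write its mod $2$ reduction as
$\bar x\tau^4$ with $\bar x$ in $k_n$.

\begin{thm}\label{thm:main}
Let $F$ be any field of characteristic different from $2$. There are elements
$a$, $b$, $\sigma$, $e$ of $\Pi_3$, defined over the prime field, that satisfy
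the relations of Definition \ref{defn:D}. Let $N_3$ be the submodule that they
generate, let $N_1$ be the kernel of the Hurewicz map to motivic cohomology,
and let $N_2=N_3+\eta N_1$. In each stem $s$ there are natural isomorphisms
\begin{align*}
\Pi_3/N_1&\cong H^{-s,3-s}(F;\Z_{(2)}),\\
N_1/N_2&\cong{}_{\rho^2}k_{1-s},\\
N_2/N_3&\cong{}_{\rho^2}k_{2-s},\\
N_3&\cong D(F)_s\big/\{\,\bar x\rho^4a : x\in H^{-s-1,3-s}(F;\Z_{(2)})\,\}.
\end{align*}
In particular, $\pi_{s,s-3}\cong D(F)_s$ for $s\geq3$. If $F$ has finite
virtual $2$-cohomological dimension, then the same description holds for the
$2$-completed sphere, with $\Z_2$ in place of $\Z_{(2)}$.
\end{thm}

For the completed sphere over $\R$, the first three layers vanish and the only
extra relation is $\rho^4a=0$. This is the answer of \cite{DI}, where $a$, $b$,
$e$ are called $\tau^2\nu$, $\tau\nu^2$, $\bar\epsilon$. That answer is an
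input to our proof.

Dugger and Isaksen found that $\sigma$ has order $32$ over $\R$, twice its
classical $2$-primary order. We can say exactly when this happens. Let $W(F)$
be the Witt ring and $I$ its fundamental ideal, with $I^n=W(F)$ for $n\leq0$.

\begin{cor}\label{cor:main}
For $s\geq8$, the group $\pi_{s,s-3}$ is $W(F)/8\oplus W(F)/I^{10-s}$.
The element $\sigma$ has order $16$ if $-1$ is a sum of four squares in $F$,
and it has order $32$ otherwise.
\end{cor}

\subsection{Higher Milnor-Witt stems}
One would like to describe every Milnor-Witt stem of every field in terms of
the real ones. We achieve this for fields that contain the field $\R_0$ of
constructible real numbers, such as extensions of a real closed field. The
module $k_*$ is graded and bounded below, so by \cite{Webb} it is a direct sum
of cyclic modules $\F_2[\rho]/(\rho^{r_i})\cdot x_i$, with $x_i$ in $k_{n_i}$
and $1\leq r_i\leq\infty$. In the next statement $\Sph/\rho^\infty$ means
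$\Sph$, and a hat denotes completion with respect to mod $2$ motivic
cohomology.

\begin{thm}\label{thm:higher}
If $F$ contains $\R_0$, then there is an isomorphism of
$\hat\pi^\R_{*,*}$-modules
\[
\hat\pi^F_{*,*}\cong
\hat\pi^\R_{*,*}\Bigl(\bigvee_i\Sigma^{-n_i,-n_i}\Sph/\rho^{r_i}\Bigr).
\]
\end{thm}

The $k$th stem of $\Sph/\rho^r$ is an extension of the $\rho^r$-torsion in
$\hat\Pi^\R_{k-1}$ by $\hat\Pi_k^\R/\rho^r$. So the computations of \cite{BI}
apply to all of these fields, through $k=11$.

\subsection{A vanishing theorem}
The difficulty in step (2) is that motivic cohomology with coefficients in
$\Z$ or $\Z/2^m$ is not generated by symbols and classes from the prime field.
Differentials on it cannot be read off from the prime field. We avoid most of
them by means of Theorem \ref{thm:vanishing}: if a completed Milnor-Witt stem
of a finite type spectrum over $\Z[1/2]$ vanishes over $\C$, then it vanishes
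over every field of characteristic different from $2$. The proof filters the
sphere over $F$ by degree in Milnor $K$-theory. This is a version, at the level
of spectra, of Hill's $\rho$-Bockstein filtration \cite{Hill}.

\subsection{Related work and open questions}
Bachmann, Burklund and Xu \cite{BBX} describe all completed stems of a field
containing the $2$-power roots of unity, as a tensor product of the complex
stems with $\KMW_*(F)$. They also have a more intricate theorem for a larger
class of fields. Theorem \ref{thm:higher} is a real counterpart of their tensor
product formula. Finite fields are treated in \cite{WO}, and certain number
rings in \cite{BO}. The group $W(F)/8$ that appears in high stems is the
$\eta$-periodic group of Bachmann and Hopkins \cite{BH}. The surjectivity
statements in Propositions \ref{prop:Q} and \ref{prop:odd} overlap with the
analysis of slice differentials in \cite{RSO2}; we give direct proofs. To our
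knowledge, no description of $\Pi_3$ over all fields has appeared before.

We do not resolve the extensions between the four layers of Theorem
\ref{thm:main} in stems $s\leq2$. We also do not compute $\Pi_k$ for $k\geq4$
over fields that do not contain $\R_0$.

\subsection{Organization of the paper}
Section \ref{sctn:back} collects background, and Section \ref{sctn:vanishing}
proves the vanishing theorem. Section \ref{sctn:R} gives the presentation over
$\R$, and Section \ref{sctn:lift} carries it to other fields. Sections
\ref{sctn:Q} and \ref{sctn:boundary} compute the remaining layers. We remove
the completion and treat odd primes in Section \ref{sctn:proof}. Theorem
\ref{thm:higher} is proved in Section \ref{sctn:higher}. The $\Ext$ data that
we use are gathered in Section \ref{sctn:tables}.

\subsection{Notation}
\begin{enumerate}
\item $\cO_j=\Z[1/2,\zeta+\zeta^{-1}]$, where $\zeta$ is a primitive
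$2^{j+2}$th root of unity, and $B=\cO_0=\Z[1/2]$.
\item A \emph{base} is one of the rings $\cO_j$ or a field of characteristic
different from $2$. Spectra over $B$ keep their names after base change, and a
superscript records the base.
\item $H\Z$ and $H$ are the integral and mod $2$ motivic Eilenberg-Mac Lane
spectra of \cite{Sp}.
\item $X$ is the fiber of $\Sph\to H\Z$. We write $\partial$ for the boundary
map $H\Z\to\Sigma X$ and for its reductions modulo $2^m$.
\item $u$ is the symbol $[2]$, and also its class in $k_1$.
\item $\Ext_S$ is the Adams $E_2$-page of the sphere over $S$, and $\Ext_S(X)$
is that of $X$.
\end{enumerate}

\section{Background}\label{sctn:back}

\subsection{Motivic cohomology}
For each base $S$ we have $\pi^S_{*,*}H=k_*(S)[\tau]$. Here $\tau$ has degree
$(0,-1)$, and $k_n(S)=H^n_\et(S;\F_2)$ has degree $(-n,-n)$. In particular,
\[
k_*(\C)=\F_2,\qquad k_*(\R)=\F_2[\rho],\qquad k_*(B)=\F_2[\rho,u]/(\rho u,u^2).
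\]
The real $2$-power cyclotomic fields have odd narrow class number and one
prime above $2$. Hence restriction from $k_n(\cO_j)$ to the real places is
onto for $n=1$ and bijective for $n\geq2$; see \cite{RO}. The dual Steenrod
algebra over $S$ is obtained from the one over $\R$ by extending scalars along
$\F_2[\rho]\to k_*(S)$ \cite{HKO17,Sp}.

The spectra $H$ and $H\Z$ are cellular, by the Hopkins-Morel equivalence
\cite{Ho,Sp}. That equivalence also gives $X$ a cell structure with finitely
many cells in each Milnor-Witt degree. One cell is $S^{1,1}$, which maps to
$\Sph$ by $\eta$. The others have positive weight and positive Milnor-Witt
degree. The module $H\wedge X$ is a wedge of suspensions of $H$, and projection
to the bottom summand gives a map $\varphi\colon X\to\Sigma^{1,1}H$ with
$\varphi(\eta)=1$.

\subsection{Completion}
Let $\Hb$ be the fiber of $\Sph\to H$. For a spectrum $A$, put
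$\hat A=\lim_f A\wedge\Sph/\Hb^{\wedge f}$ and $\hat\pi_{s,w}A=\pi_{s,w}\hat A$.
The layers of this tower are $A\wedge H\wedge\Hb^{\wedge f}$. Each
$H\wedge\Hb^{\wedge f}$ is a wedge of spectra $\Sigma^{p,q}H$ with $p\geq0$ and
$p-q\geq0$, finitely many for each value of $p-q$. We use two facts.
\begin{enumerate}
\item If $A$ is bounded below, then $\hat A$ is the $(2,\eta)$-completion of
$A$ \cite[Theorem 2.3]{BO}. In particular, $A\to\hat A$ is an $H$-equivalence.
\item Over a field of finite virtual $2$-cohomological dimension, the
$2$-completion of a very effective spectrum $A$ has homotopy groups
$\hat\pi_{*,*}A$ \cite{HKO11,BH}.
\end{enumerate}
The spectrum $H\Z$ has no completed homotopy in positive stems. So
$\hat\pi_{s,w}X\to\hat\pi_{s,w}$ is bijective for $s\geq1$ and injective for
$s=0$.

Pushforward along a map of bases preserves colimits, so it satisfies the
projection formula for cellular spectra. Likewise, replacing $A$ by its
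cellular approximation does not change $\pi_{*,*}(A'\wedge A)$ when $A'$ is
cellular.

\subsection{Milnor-Witt $K$-theory}
The group $\KMW_n(F)$ is the fiber product of $K^M_n(F)$ and $I^n$ over $k_n$
\cite{Mo04}. We call the two components the \emph{Milnor part} and the
\emph{Witt part}. The multiples of $\omega$ are the elements with zero Witt
part, and they form the annihilator of $\eta$. We have $[t^2]=\omega[t]$. It
follows that $u$ is zero in $\hat\pi^\R_{-1,-1}$. It also follows that
$\omega=2$ and $\rho=2[\sqrt{-1}]$ over any field that contains $\sqrt{-1}$.

A finite separable extension gives a transfer on the homotopy groups of every
spectrum. It is natural in the spectrum, satisfies the projection formula, and
induces the usual norm on Milnor $K$-theory and Galois cohomology.

\begin{lemma}\label{lem:Witt}
Let $x$ in $k_n(F)$ satisfy $\rho^rx=0$, where $r\geq1$. Then $x$ has a lift
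$\tilde x$ in $\KMW_n(F)$ such that $\rho^r\tilde x$ is a sum of transfers
$\tr_{E/F}(\rho v)$ from fields $E$ that contain $\sqrt{-1}$. In particular,
$\rho^r\tilde x$ is a multiple of $2$ and a multiple of $\omega$.
\end{lemma}

\begin{proof}
If $r=1$, then $x$ is a norm from $F(\sqrt{-1})$, and we take $\tilde x$ to be
a transfer. Let $r\geq2$. By \cite[Theorem 2.1]{OVV}, $x$ is a sum of norms
from finite extensions over which $\rho^r$ is zero in $k_r$. (In positive
characteristic, $\rho^2$ is already zero in $k_2(F)$.) So we may assume that
$x=1$.

By the first case, $\rho^{r-1}$ is congruent modulo $(\omega,\eta)$ to a
transfer $\tr(v)$ from $F(\sqrt{-1})$. Then $\rho^r$ and $\tr(\rho v)$ have the
same Milnor part. The Witt part of $\tr(\rho v)$ is zero. The Witt part of
$\rho^r$ is an $r$-fold Pfister form in $I^{r+1}$, so it is zero by the
Arason-Pfister theorem. Hence $\rho^r=\tr(\rho v)$.
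\end{proof}

\section{The vanishing theorem}\label{sctn:vanishing}

A spectrum $Z$ over $B$ has \emph{finite type} if $H\wedge Z$ is a cell
$H$-module with only finitely many cells of Milnor-Witt degree at most $c$,
for each $c$. A cellular spectrum $T$ over $B$ is \emph{pure with homology $J$}
if $\pi_{*,*}(H\wedge T)\cong J[\tau]$ as a $k_*(B)[\tau]$-module. Here $J$ is
a graded $k_*(B)$-module that is bounded below, with $J_n$ in degree $(-n,-n)$.
Let $p_*$ be pushforward from $\C$ to $B$.

\begin{lemma}\label{lem:project}
Let $T$ be pure with homology $J$, and suppose that $J$ vanishes below degree
$n$. Let $V$ be a wedge of copies of $S^{-n,-n}$ over $\C$, indexed by a basis
of $J_n$. There is a map $T\to p_*\hat V$ that induces the projection
$J[\tau]\to J_n[\tau]$ on homology.
\end{lemma}

\begin{proof}
The algebra $k_*(B)$ is connected, so $J$ has a free resolution whose $i$th
term is generated in degrees $m\geq n+i$. Realizing this resolution builds
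$H\wedge T$ from cells of degrees $(i-m,-m)$. All of these cells have stem at
most $-n$.

The homotopy of $p_*(H\wedge V)$ is $J_n[\tau]$, concentrated in stem $-n$.
The projection defines a map on the cells with $i=0$. It extends to
$H\wedge T$, because the remaining attaching maps have stem less than $-n$.
This gives a map $T\to p_*(H\wedge V)$.

The obstructions to lifting it through the Adams tower of $V$ are $H$-module
maps from $H\wedge T$ to $\Sigma p_*(V\wedge H\wedge\Hb^{\wedge f})$. These
targets have homotopy only in stems greater than $-n$, so the obstructions
vanish. We obtain a map $T\to p_*\hat V$. It has the stated effect on homology,
since $H\wedge p_*\hat V\simeq p_*(H\wedge V)$.
\end{proof}

\begin{thm}\label{thm:vanishing}
Let $Z$ be a spectrum of finite type over $B$. If $\hat\Pi_k^\C Z=0$, then
$\hat\Pi_k^FZ=0$ for every field $F$ of characteristic different from $2$.
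\end{thm}

\begin{proof}
Let $T_0$ be the cellular approximation to the pushforward of the sphere from
$F$ to $B$. It is pure with homology $k_*(F)$. Inductively, let $T_{n+1}$ be
the cellular approximation to the fiber of the map $T_n\to p_*\hat V_n$ of
Lemma \ref{lem:project}. Then $T_n$ is pure with homology $k_{\geq n}(F)$.

Fix $(s,w)$ with $s-w=k$, and put
\[
G(A)=\lim_f\ \map\bigl(S^{0,w},\,A\wedge Z\wedge\Sph/\Hb^{\wedge f}\bigr).
\]
Each $Z\wedge\Sph/\Hb^{\wedge f}$ is cellular. Therefore $\pi_sG(T_0)$ is
$\hat\pi^F_{s,w}Z$, and the cofiber of $G(T_{n+1})\to G(T_n)$ has $s$th
homotopy group $\hat\pi^\C_{s,w}(V_n\wedge Z)$.

This last group is zero. Indeed, the homotopy groups of
$Z\wedge\Sph/\Hb^{\wedge f}$ over $\C$ are finite, so they form Mittag-Leffler
towers in $f$. In Milnor-Witt degree $k$ these towers have limit zero, so they
are pro-zero. Both properties pass to a direct sum of copies of one tower.

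Next, $\lim_nG(T_n)$ is contractible. By exchanging limits, it suffices to
check this for each layer $Z\wedge H\wedge\Hb^{\wedge f}$. The homology of
$T_n$ lies in non-negative Milnor-Witt degrees and in stems at most $-n$. So
only finitely many cells of the layer can contribute to a given bidegree, and
none of them contributes when $n$ is large.

Thus $G(T_0)$ is the limit of the tower $G(T_0)/G(T_n)$, whose successive
fibers have trivial $\pi_s$. Every stage has trivial $\pi_s$, and the
transition maps are onto on $\pi_{s+1}$. The Milnor sequence gives
$\pi_sG(T_0)=0$.
\end{proof}

The second sequence below appears for the sphere in \cite{BI}. The first is a
relative of the pullback square of \cite{BO}.

\begin{lemma}\label{lem:LES}
For $Z$ of finite type, there are natural long exact sequences
\begin{gather*}
\hat\pi^\C_{s+1,w+1}Z\xrightarrow{\ \iota\ }\hat\pi^B_{s,w}Z\to
\hat\pi^\R_{s,w}Z\to\hat\pi^\C_{s,w+1}Z,\\
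\hat\pi^\R_{s+1,w+1}Z\xrightarrow{\ \rho\ }\hat\pi^\R_{s,w}Z\to
\hat\pi^\C_{s,w}Z\to\hat\pi^\R_{s,w+1}Z.
\end{gather*}
\end{lemma}

\begin{proof}
Let $q_*$ be pushforward from $\R$ to $B$. The cellular approximations to the
fiber of $\Sph\to q_*\Sph$ and to $q_*(\Sph/\rho)$ are pure. Their homologies
are $\F_2\{u\}$ and $\F_2$. In both cases the map of Lemma \ref{lem:project} is
an isomorphism on homology.
\end{proof}

\begin{lemma}\label{lem:low}
Let $X'$ be $X$ or $X/2^m$.
\begin{enumerate}
\item Multiplication $\rho\colon\hat\pi^\R_{s+1,*}X'\to\hat\pi^\R_{s,*}X'$ is
onto for $s\leq0$ and injective for $s\leq-1$.
\item The group $\hat\pi^{\cO_j}_{-1,*}X'$ injects into the product of the
corresponding groups at the real places.
\item Over $B$, we have $\hat\pi_{-1,*}X'=\rho\cdot\hat\pi_{0,*}X'$, and both
$\omega$ and $u$ kill $\hat\pi_{0,*}X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
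The cells of $X'$ have positive stem, so $\hat\pi^\C_{s,*}X'=0$ for $s\leq0$.
Lemma \ref{lem:LES} gives (1). It also shows that restriction from $B$ to $\R$
is onto in stem $0$ and bijective in stem $-1$.

For (2), let $T$ be the fiber of the map from the pushforward of the sphere
over $\cO_j$ to the product of the pushforwards from the real places. Its
homology vanishes in stems below $-1$. So no layer of the Adams tower of
$X'\wedge T$ has homotopy in negative stems, and
$\hat\pi_{-1,*}(X'\wedge T)=0$.

In (3), the claims about $\rho$ and $u$ can be checked over $\R$. Let $c$ lie
in stem $0$. Over $\R$ it is a multiple of $\rho$, so $\omega c=\iota(z)$ for
some $z$ in $\hat\pi^\C_{1,*}X'$. This group is spanned by the elements
$\tau^i\eta$, which $\varphi$ detects. (The map $\varphi$ extends over
$X/2^m$.) On the homotopy of $H$, the map $\iota$ is injective and $\omega$
acts by zero. Hence $z=0$.
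\end{proof}

\section{The presentation over $\R$}\label{sctn:R}

We use the following results of \cite{DI}. The $\F_2[\rho]$-module $\Ext_\R$ in
Milnor-Witt degrees $1$ through $4$ is given by Table \ref{tab:R}. It satisfies
$h_1h_2=h_0\cdot\tau h_2^2=h_0c_0=0$ and
\[
h_1\cdot\tau^2h_2=\rho^2\cdot\tau h_2^2,\quad h_1\cdot\tau h_2^2=\rho c_0,\quad
h_0^3\cdot\tau^2h_2=\rho^6h_1c_0,\quad h_0^4h_3=\rho^3h_1^2c_0.
\]
No Adams differential starts in Milnor-Witt degree at most $4$, and there is a
hidden $\eta$ extension from $h_1^2h_3$ to $h_1^2c_0$. The classes $\rho$,
$h_0$, $h_1$ detect $\rho$, $\omega$, $\eta$, and
$\hat\Pi_0^\R=\Z_2[\rho,\eta]/(\omega\rho,\omega\eta)$. The constant Hopf maps
$\eta_\tp$ and $\nu_\tp$ are detected by $\tau h_1+\rho^2h_2$ and
$\tau^2h_2+\rho^4h_3$.

\begin{prop}\label{prop:R}
The $\hat\Pi_0^\R$-module $\hat\Pi^\R_3X$ is presented by the generators and
relations of Definition \ref{defn:D}. The generators are detected in $\Ext_\R$
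by $\tau^2h_2$, $\tau h_2^2$, $h_3$, $c_0$, and $\partial\tau^4=\rho^4a$. The
module $\hat\Pi_4^\R X$ is finite and lies in positive stems.
\end{prop}

\begin{proof}
We first work in the sphere, starting from any elements with the stated
detecting classes. In stems $0$ and $-1$, the only classes of filtration at
least $2$ are $\rho$-multiples of $h_1h_3$ and $h_1^2h_3$. Change $a$ by a
multiple of $\rho^5\eta\sigma$ and $b$ by a multiple of $\rho^3\eta^2\sigma$,
so that $\rho^4a=\rho^6b=0$. The element $\rho^7e$ is zero because nothing in
its degree has filtration above $3$.

If $\omega b$ or $\omega e$ were non-zero, it would be detected by
$\rho^3h_1c_0$ or $\rho^2h_1^2c_0$ respectively. These classes are not killed
by $\rho$, so $\omega b=\omega e=0$.

The element $\eta b-\rho e$ has filtration at least $4$ and is killed by
$\omega$. Since $h_0^4h_3$ is non-zero, it is a multiple of $\rho^2\eta e$.
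As in \cite[Section 8]{DI}, change $e$ by a multiple of $\rho\eta e$ so that
$\eta b=\rho e$.

The element $\eta a-\rho^2b$ has filtration at least $3$ and is killed by
$\rho^4$. So it does not involve $\rho^5h_1^2h_3$, and it is a multiple of
$\rho^4e=-2\rho^2b$. Multiplying $b$ and $e$ by the same odd integer, we obtain
$\eta a=\rho^2b$.

The relations for $\omega^3a$ and $\omega^4\sigma$ hold in $\Ext_\R$, and their
degrees contain nothing of higher filtration. The group in stem $10$ is cyclic
and generated by $\eta^2e$. By the hidden extension, we can multiply $\sigma$
by an odd integer so that $\eta^3\sigma=\eta^2e$.

All eight relations lie in non-negative stems, so they hold in $X$. Recall that
$\hat\pi^\R_{*,*}H\Z=\Z_2[\rho,\tau^2]/(2\rho)$. By Table \ref{tab:R}, the image
of $\hat\Pi_4^\R$ in this ring is $\Z_2\{2\tau^4\}$, and the kernel is the part
in positive stems. This proves the last assertion. It also shows that
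$\hat\Pi_3^\R X$ is an extension of $\hat\Pi_3^\R$ by
$\F_2[\rho]\{\partial\tau^4\}$. By Lemma \ref{lem:low}(1), $\rho^4a$ is non-zero
in $X$. Hence it equals $\partial\tau^4$, and the four elements generate.

Finally, filter the abstractly presented module by adjoining $e$, $\sigma$,
$b$, $a$ in this order. The successive quotients are cyclic, and they are
killed by the ideals
\[
(\omega,\rho^7,\rho^4\eta^2,\rho^3\eta^3),\qquad(\omega^4,\eta^3),\qquad
(\omega,\eta,\rho^6),\qquad(\eta,\omega^3).
\]
Comparison with Table \ref{tab:R} shows that in each stem the presented module
is no larger than the finite group $\hat\Pi_3^\R X$. So the surjection is an
isomorphism.
\end{proof}

\section{From $\R$ to other fields}\label{sctn:lift}

As an $\F_2[\rho]$-module, $k_*(B)$ is $\F_2[\rho]\oplus\F_2\{u\}$. Hence
\[
\Ext_B=\Ext_\R\oplus\,u\Ext_\C,
\]
where $\Ext_\R$ is a subring and restriction to $\R$ is the projection. The
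$E_1$-page over $B$ is finite in each degree, so the spectral sequence
converges strongly. Table \ref{tab:C} lists the part of $\Ext_\C$ that we need.

The element $\omega$ is detected over $B$ by $h_0$, rather than by $h_0+uh_1$.
This is because $\omega\eta=0$, while $uh_1^2$ has filtration too low to be
hit in its stem.

\begin{lemma}\label{lem:lift}
Every element of $\hat\pi^\R_{s,w}$ with $s\geq1$ and $1\leq s-w\leq4$ lifts to
an element of $\hat\pi^B_{s,w}$ that is represented by the same class of
$\Ext_\R$.
\end{lemma}

\begin{proof}
By successive approximation, it suffices to show that $\rho$, $h_0$, $h_1$,
$\tau h_1$, $h_2$, $\tau^2h_2$, $\tau h_2^2$, $h_3$, $c_0$ and $\tau c_0$ are
permanent cycles over $B$. A differential on one of these classes $x$ restricts
to zero over $\R$. So it has the form $uy$, where $y$ has the same stem as $x$,
Milnor-Witt degree one less, and filtration at least two greater.

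Table \ref{tab:C} leaves only two possibilities. The first is
$d_2(h_2)=uh_1^3$, which is ruled out by $h_1h_2=0$. The second is a
differential on $\tau^2h_2$. But $\nu_\tp$ is defined over $B$, and $u\Ext_\C$
is zero in its degree. So $\tau^2h_2+\rho^4h_3$ is a permanent cycle.
\end{proof}

\begin{prop}\label{prop:B}
The generators of Proposition \ref{prop:R} have lifts to $\hat\Pi_3^BX$ that
are detected by the same classes and satisfy the relations of Definition
\ref{defn:D}.
\end{prop}

\begin{proof}
We may work in the sphere. Choose lifts as in Lemma \ref{lem:lift}. For each
relation, the difference of the two sides restricts to zero over $\R$. If it is
non-zero, then it is detected in $u\Ext_\C$. Table \ref{tab:relations} lists
the possible detecting classes, together with the lower bounds on filtration
that come from the relations in $\Ext_\R$. The first six relations follow at
once.

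The remaining possibilities are $\omega b=u\omega^3\sigma$ and
$\eta^3\sigma-\eta^2e=u\eta^3e$. In the first case, replace $b$ by
$b-u\omega^2\sigma$. In the second case, replace $e$ by $e+u\eta e$. These
changes affect neither the restrictions to $\R$ nor the detecting classes, so
the first six relations still hold.
\end{proof}

From now until the end of Section \ref{sctn:boundary}, the field $F$ has finite
virtual $2$-cohomological dimension.

\begin{prop}\label{prop:inj}
The resulting map $D(F)\to\hat\Pi_3^FX$ is injective.
\end{prop}

\begin{proof}
Build a finite complex $Y$ over $B$ as follows. Take four spheres of
Milnor-Witt degree $3$ for the generators, and attach eight cells along the
relations. Then wedge on one sphere of Milnor-Witt degree $4$ for each non-zero
homogeneous element of $\hat\Pi_4^\R X$. Lemma \ref{lem:lift} and Proposition
\ref{prop:B} give a map $Y\to\hat X$. Its cofiber $Z$ has finite type, because
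$H\wedge\hat X\simeq H\wedge X$.

Over $\R$, this map is onto on $\hat\Pi_4$ by construction, and it is bijective
on $\hat\Pi_3$ by Proposition \ref{prop:R}. Also $\hat\Pi_2^\R Y=0$. Therefore
$\hat\Pi_3^\R Z=\hat\Pi_4^\R Z=0$. Lemma \ref{lem:LES} gives
$\hat\Pi_4^\C Z=0$, and Theorem \ref{thm:vanishing} gives $\hat\Pi_4^FZ=0$.
So $\hat\Pi_3^FY\to\hat\Pi_3^FX$ is injective.

By Morel's theorem, $\Pi_3^FY=D(F)$ and $\Pi_2^FY=0$. The relations imply
$\rho^3\eta^3e=0$, and then that $32=\omega^5-\rho^5\eta^5$ kills all four
generators. So $2$-completion does not change $\Pi_3^FY$.
\end{proof}

\section{The quotient by $D(F)$}\label{sctn:Q}

We now use the Adams spectral sequence for $X$. The $E_2$-page for $H\Z$ over
$\R$ is $\F_2[\rho,\tau^2,h_0]/(\rho h_0)$, and the homology of $\Sph$ injects
into that of $H\Z$. The resulting long exact sequence describes $\Ext_\R(X)$ in
Milnor-Witt degrees $1$ through $4$. Start with Table \ref{tab:R}, delete the
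two $h_0$-towers in stem $0$, and lower all filtrations by one. Then adjoin
$\F_2[\rho]\{\partial\tau^2\}$ and $\F_2[\rho]\{\partial\tau^4\}$ in filtration
$0$. Filtration $0$ has no $\rho$-torsion, so
$\partial\tau^4=\rho^4\cdot\tau^2h_2$. In positive stems the spectral sequences
for $X$ and $\Sph$ agree over every base, apart from the shift in filtration.

The cobar complex for $X$ over $\R$ is free over $\F_2[\rho]$, and tensoring it
with $k_*$ gives the cobar complex over $F$. So there is a short exact sequence
\[
0\to\Ext^f_\R(X)\otimes_{\F_2[\rho]}k_*\to\Ext_F^f(X)\to
\Tor^{\F_2[\rho]}_1(\Ext_\R^{f+1}(X),k_*)\to0.
\]
The $\Tor$ term in a given Milnor-Witt degree comes from $\Ext_\R(X)$ in the
next lower degree.

\begin{lemma}\label{lem:exponent}
The Adams filtration on $\hat\pi^F_{s,w}X$ is finite when $s-w$ is $3$ or $4$,
so each of these groups has finite exponent. Moreover, $8\,\hat\Pi_2^FX=0$.
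\end{lemma}

\begin{proof}
In Milnor-Witt degree $2$, the $E_2$-page lies in filtrations $0$, $1$ and $2$.
In degrees $3$ and $4$, only the classes $h_1^jc_0$ can contribute in high
filtration. In a fixed bidegree they contribute the cokernel or kernel of
$\rho^3$ in a degree of $k_*$ that grows with $j$. These vanish for large $j$,
since $\rho$ acts bijectively above the virtual cohomological dimension. The
claims follow from conditional convergence.
\end{proof}

The map $\varphi$ induces a homomorphism from $\hat\pi^F_{s,s-3}X$ to
$k_{1-s}\{\tau^3\}\cong k_{1-s}$.

\begin{prop}\label{prop:Q}
The image of $\varphi$ on $\hat\Pi^F_3X$ is ${}_{\rho^2}k_*$. Its kernel
contains $D(F)$, and multiplication by $\eta$ induces an isomorphism
$\hat\Pi_3^FX/\ker\varphi\to\ker\varphi/D(F)$.
\end{prop}

\begin{proof}
In Milnor-Witt degree $3$, every class in the tensor term represents an element
of $D(F)$. The $\Tor$ term consists of two copies of ${}_{\rho^2}k_*$, in
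filtrations $0$ and $1$. They come from $(\tau h_1)^2$ and $h_1(\tau h_1)^2$.
No differential can hit these filtrations.

The relation $\rho^2(\tau h_1)^2=0$ comes from the $\rho$-Bockstein
differential on $\tau^3h_1$ \cite[Section 5]{DI}. So the class indexed by $x$
in the first copy has coefficient $x\tau^3$ on the bottom cell of $X$. The map
$\varphi$ vanishes on $a$, $b$, $\sigma$, $e$ for degree reasons. Thus
$\varphi(y)$ is the component of $y$ in the first copy.

If $\varphi(y)=0$, subtract an element of $D(F)$ to move $y$ into positive
filtration, and let $\psi(y)$ be its component in the second copy. This is well
defined. Indeed, filtration $0$ of the tensor term is free over $k_*$ on
$\tau^2h_2$ and $h_3$. So an element of $D(F)$ of positive filtration is a
combination of $\omega a$, $\eta a$, $\omega\sigma$, $\eta\sigma$, $b$, $e$,
and its class lies in the tensor term. If $\psi(y)=0$ too, then further
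subtraction and Lemma \ref{lem:exponent} show that $y$ lies in $D(F)$. Hence
$\psi$ embeds $\ker\varphi/D(F)$ in ${}_{\rho^2}k_*$. Naturality of the $\Tor$
term gives $\psi(\eta y)=\varphi(y)$.

It remains to realize each $x$ in ${}_{\rho^2}k_*$ as a value of $\varphi$. By
Lemma \ref{lem:low}(1), $\partial\tau^2=\rho^2t$ over $\R$ for some $t$ in
$\hat\pi_{1,0}^\R X$. Lift $t$ to $B$ by Lemma \ref{lem:lift}. By Lemma
\ref{lem:low}(2), the boundary of the mod $2$ class $\tau^2$ over $B$ is the
image of $\rho^2t$ in $X/2$. Choose $\tilde x$ as in Lemma \ref{lem:Witt}. Then
$\tilde x\rho^2t$ is a multiple of $2$, so $\partial(x\tau^2)=0$. Therefore
$x\tau^2$ lifts to $\hat\pi^F_{*,*}(\Sph/2)$.

The element $\eta_\tp$ has order $2$, so it extends to a map
$\Sigma\Sph/2\to\hat X$. The composite with $\varphi$ is $\tau$ times the
Hurewicz map $\Sph/2\to H$. It takes the lift of $x\tau^2$ to $x\tau^3$.
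\end{proof}

\section{The boundary maps}\label{sctn:boundary}

To pass from $X$ to $\Sph$, we need the two boundary maps in
\begin{equation}\label{eq:LES}
\hat\Pi_4H\Z\xrightarrow{\ \partial\ }\hat\Pi_3X\to\hat\Pi_3\to\hat\Pi_3H\Z
\xrightarrow{\ \partial\ }\hat\Pi_2X.
\end{equation}
For the first, we use a permutation resolution in the manner of \cite{CTS}.

\begin{prop}\label{prop:even}
If $x$ lies in $H^{n,n+4}(F;\Z_2)$, then $\partial x=\bar x\rho^4a$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:exponent}, it suffices to prove the formula in $X/2^m$ for
all $x$ in $H^{n,n+4}(F;\Z/2^m)$ and all $m$. We may assume $n\geq0$.

The Galois group acts on $\Lambda=\mu_{2^m}^{\otimes4}$ through a cyclic group
$\Gamma$, since $-1$ in $\Z_2^\times$ acts trivially. For each subgroup $U$ of
$\Gamma$, let $E_U$ be the fixed field and let $\theta_U$ generate $\Lambda^U$.
The field $E_U$ receives a map from some $\cO_j$ over which $\theta_U$ is
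defined.

These generators give a surjection $\bigoplus_U\Z[\Gamma/U]\to\Lambda$. Its
kernel $L$ satisfies $H^1(U;L)=0$ for every $U$. Since $\Gamma$ is cyclic, the
theorem of Endo and Miyata \cite{EM} says that $L$ is a direct summand of a
permutation lattice. Voevodsky's form of Hilbert's Theorem 90 \cite{V} says
that $H^{n+1}_\et(E;\Z_{(2)}(n))=0$ for fields $E$. It follows that
$H^{n+1}_\et(F;L\otimes\Z_{(2)}(n))=0$. Hence $H^{n,n+4}(F;\Z/2^m)$ is generated
by the transfers of products $y\theta_U$, with $y$ in $K^M_n(E_U)$.

Both sides of the formula commute with transfers and with multiplication by
symbols. So it suffices to check it for $\theta_U$ over $\cO_j$. By Lemma
\ref{lem:low}(2), this can be done at the real places. There $\theta_U$ is a
multiple of $\tau^4$, and Proposition \ref{prop:R} applies.
\end{proof}

\begin{prop}\label{prop:odd}
The map $\partial\colon\hat\Pi_3^FH\Z\to\hat\Pi_2^FX$ is zero.
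\end{prop}

\begin{proof}
We first note that $\Pi_1\to\Pi_1H\Z$ is onto. Indeed, $\Pi_0X$ is generated by
the bottom cell $\eta$, which is killed by $\omega$ because $\pi_{2,1}H\Z=0$.
Since $\omega$ generates the annihilator of $\eta$ in $\KMW_*(F)$, the map
$\Pi_0X\to\Pi_0$ is injective.

Let $M$ be the cofiber of
$(\rho,\omega^2)\colon S^{-1,-1}\vee S^{0,0}\to S^{0,0}$ over $B$, and let $q_1$
and $q_2$ be the projections to its cells $S^{0,-1}$ and $S^{1,0}$. In $H\Z$ we
have $2\rho=0$ and $2\omega^2=8$. So there is a map $g\colon M\to H\Z/8$ that
is $2$ on the bottom cell and has integral Bockstein $\beta g=q_2$.

The mod $2$ reduction of $g$ is either $0$ or $\tau q_1$. The restriction of
$g$ to $\Sph/\rho$ lifts to an integral class that is $2$ modulo $8$ on the
bottom cell. This class is not divisible by $2$, because $\rho$ is non-zero in
$H^{1,1}(B;\Z_{(2)})$. Hence the reduction of $g$ is $\tau q_1$.

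Now let $x$ lie in $H^{n,n+3}(F;\Z_2)$, with mod $2$ reduction $\bar x\tau^3$.
Then $\Sq^1(\bar x\tau^3)=0$ gives $\rho\bar x=0$. By Lemma \ref{lem:Witt},
choose a lift $\tilde x$ of $\bar x$ such that $\rho\tilde x$ has zero Witt
part.

The module $\mu_8^{\otimes2}$ is trivial, so $\tau^2$ lifts to a class $\theta$
in $H^{0,2}(B;\Z/8)$, and $x\equiv\theta x'$ modulo $8$ for some $x'$ in
$H^{n,n+1}(F;\Z/8)$. Put $y=\beta x'$ in $K^M_{n+1}(F)$. Then $4y$ is the
integral Bockstein of $\bar x\tau$, which is the Milnor part of $\rho\tilde x$.
The Bockstein of $\theta x'$ is zero, and $\beta\theta$ reduces modulo $2$ to a
combination of $\rho\tau$ and $u\tau$. By the Leibniz rule, $y$ reduces to
$\lambda u\bar x$, where $\lambda$ is $0$ or $1$. So $y$ has a lift of the form
\[
\tilde y=\lambda u\tilde x+\omega y_1 .
\]
We have $\rho\tilde x+\omega^2\tilde y=0$, since its Milnor and Witt parts both
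vanish. Hence there is an element $z$ of $\pi^F_{-n,-n-1}M$ with
$q_1z=\tilde x$ and $q_2z=\tilde y$.

The difference $x'-gz$ has zero Bockstein and zero mod $2$ reduction. So it is
the reduction of twice an integral class, and that class lifts to $\Pi_1$.
Changing $z$ on the bottom cell, we may assume that $x'=gz$.

The composite $\partial\circ\theta g$ is defined over $B$. On the bottom cell
it is $\omega\,\partial\theta$, which is zero by Lemma \ref{lem:low}(3).
Therefore it equals $\gamma_1q_1+\gamma_2q_2$, where $\gamma_1$ and $\gamma_2$
are elements of $\hat\pi^B_{*,*}(X/8)$ in stems $-1$ and $0$. The image of
$\partial x$ in $X/8$ is $\gamma_1\tilde x+\gamma_2\tilde y$.

Apply Lemma \ref{lem:low}(3) again. The second term is zero because $u$ and
$\omega$ kill $\gamma_2$. Also $\gamma_1=\rho\gamma'$ with $\gamma'$ in stem
$0$, so the first term is $-\gamma'\omega^2\tilde y=0$. Thus $\partial x$ is a
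multiple of $8$, and it vanishes by Lemma \ref{lem:exponent}.
\end{proof}

\section{The uncompleted Milnor-Witt stem}\label{sctn:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $F$ has finite virtual $2$-cohomological dimension. The
statement for the completed sphere follows from \eqref{eq:LES} and Propositions
\ref{prop:inj}, \ref{prop:Q}, \ref{prop:even} and \ref{prop:odd}.

Rationally, the sphere is the sum of rational motivic cohomology \cite{CD} and
a spectrum concentrated in Milnor-Witt degree $0$ \cite{ALP}. So
$\Pi_kX\otimes\mathbb Q=0$ for $k\neq0$. By Lemma \ref{lem:exponent}, the
groups $\hat\Pi_3X$ and $\hat\Pi_4X$ are torsion. The fiber of the map from $X$
to its $2$-completion is rational, so it has no homotopy in Milnor-Witt degrees
$2$ and $3$. Therefore $\Pi_3X\to\hat\Pi_3X$ is bijective and
$\Pi_2X\to\hat\Pi_2X$ is injective.

In particular, $a$, $b$, $\sigma$, $e$ lie in the uncompleted groups of the
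prime field, and the four propositions hold without completion. The uncompleted
version of \eqref{eq:LES} gives the theorem for $F$.

An arbitrary field is the filtered union of its finitely generated subfields,
and these have finite virtual cohomological dimension. All of the uncompleted
groups and maps in the theorem commute with filtered unions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In stems at least $7$, the relations $\eta a=\rho^2b$ and $\eta b=\rho e$
eliminate $a$ and $b$. The other relations involving $a$ and $b$ then follow
from $\rho^3\eta^3e=0$, which is $\eta$ times the relation for
$\omega^4\sigma$. Recall that $\KMW_n(F)/\omega=I^n$ and that $\rho\eta=-2$ in
$W(F)$. So a stem $s\geq8$ is generated over $W(F)$ by $\eta^{s-8}e$ and
$\eta^{s-8}(\eta\sigma-e)$. The only relations say that these are killed by $8$
and by $I^{10-s}$ respectively.

We have $16\sigma=\rho^3\eta^2e$, which has order at most $2$ and vanishes if
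$8=0$ in $W(F)$. Sending $\sigma$ to $1$ and $e$ to $\eta$ defines a map from
$D(F)_7$ to $\KMW_0(F)/(\omega^4-\rho^3\eta^3)$. Taking ranks shows that
$\sigma$ has order at least $16$. If $16\sigma=0$, then
$16=v(\omega^4-\rho^3\eta^3)$ for some $v$ of rank $1$. So $8(2-v)=0$ in the
local ring $W(F)_{(2)}$, where $2-v$ is a unit. Finally, $8=0$ in $W(F)$ exactly
when $-1$ is a sum of four squares.
\end{proof}

The odd primes are much easier, and we record the answer for completeness.

\begin{prop}\label{prop:odd-primes}
Let $\ell$ be an odd prime that is invertible in $F$. After localization at
$\ell$, the group $\pi_{s,s-3}$ is the direct sum of $W(F)/3$ and a group
that has a filtration with quotients $K^M_{7-s}(F)/15$, $K^M_{3-s}(F)/3$ and
$H^{-s,3-s}(F;\Z)$.
\end{prop}

\begin{proof}
Split the $\ell$-local sphere into its plus and minus parts. By \cite{Ba}, the
minus part contributes the continuous functions from the space of orderings of
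$F$ to the $\ell$-part of the classical $3$-stem. This gives $W(F)/3$.

For the plus part, we may assume that $F$ is finitely generated. By transfer,
its slice spectral sequence is a retract of the one over
$F'=F(\sqrt{-1},\mu_\ell)$, which converges by \cite{Le}. By
\cite[Theorem 2.12]{RSO1}, the slices with homotopy in Milnor-Witt degree at
most $3$ are the $\ell$-localizations of $H\Z$, $\Sigma^{3,2}H\Z/3$ and
$\Sigma^{7,4}H\Z/15$. Their homotopy in degree $3$ gives the three listed
groups. It remains to show that there are no differentials among these slices
over $F'$.

The two possible targets split off from the corresponding slices of
$\Sph/\ell$, so we may work with $\Sph/\ell$. Its three slices have homotopy
generated over $K^M_*(F')$ by classes in stem $0$, in stems $3$ and $4$, and in
stems $7$ and $8$ respectively. The generators are defined over a subfield of
$\ell$-cohomological dimension at most $2$. A differential on a generator would
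have a coefficient of degree at least $4$ in the mod $\ell$ Milnor $K$-theory
of that subfield. So it is zero.
\end{proof}

\section{Higher Milnor-Witt stems}\label{sctn:higher}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
The inclusions $\R_0\subset\R$ and $\R_0(\sqrt{-1})\subset\C$ induce
isomorphisms on $k_*$. So they induce isomorphisms on the completed homotopy of
cellular spectra. In particular, $\rho$ is zero in $\hat\pi^E_{-1,-1}$ for
every field $E$ that contains $\R_0(\sqrt{-1})$.

If $r_i$ is finite, then Lemma \ref{lem:Witt} gives a lift $\tilde x_i$ of $x_i$
such that $\rho^{r_i}\tilde x_i$ is a sum of transfers of multiples of $\rho$
from such fields. Hence $\rho^{r_i}\tilde x_i$ is zero in $\hat\pi^F_{*,*}$. If
$r_i$ is infinite, choose any lift. Let $f_*$ be pushforward from $F$ to $\R_0$.
The lifts define a map
\[
\bigvee_i\Sigma^{-n_i,-n_i}\Sph/\rho^{r_i}\to f_*\hat\Sph
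\]
over $\R_0$. On homology it is the map
$\bigoplus_i\F_2[\rho,\tau]/(\rho^{r_i})\cdot x_i\to k_*(F)[\tau]$, which is an
isomorphism. So it induces an isomorphism on the homotopy of every layer of the
Adams tower, and hence on $\hat\pi_{*,*}$. For the target, these groups are
$\hat\pi^F_{*,*}$ by the projection formula.
\end{proof}

\section{Tables}\label{sctn:tables}

Tables \ref{tab:R} and \ref{tab:C} restate data from \cite{DI}. Each class is
followed by its stem and filtration. In Table \ref{tab:R}, a third entry $r$
means that the class generates a copy of $\F_2[\rho]/(\rho^r)$, with $r=\infty$
for a free module. Unless a range is given, $i$ runs over the non-negative
integers.

\begin{table}[ht]
\caption{$\F_2[\rho]$-module generators of $\Ext_\R$}\label{tab:R}
\begin{tabular}{cl}
\toprule
$s-w$ & generators\\
\midrule
1 & $\tau h_1\,(1,1;2)$,\quad $h_1\cdot\tau h_1\,(2,2;2)$,\\
  & $h_2\,(3,1;\infty)$,\quad $h_0h_2\,(3,2;1)$,\quad $h_0^2h_2\,(3,3;1)$\\[3pt]
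2 & $h_0^i\cdot\tau^2h_0\,(0,i+1;1)$,\quad $(\tau h_1)^2\,(2,2;2)$,\\
  & $h_1(\tau h_1)^2\,(3,3;2)$,\quad $h_2^2\,(6,2;\infty)$\\[3pt]
3 & $\tau^2h_2\,(3,1;4)$,\quad $h_0^i\cdot\tau^2h_2\,(3,i+1;1)$ for $i=1,2$,\quad
    $\tau h_2^2\,(6,2;6)$,\\
  & $h_1^ih_3\,(7+i,1+i;\infty)$ for $i\leq2$,\quad
    $h_0^ih_3\,(7,i+1;1)$ for $i=1,2,3$,\\
  & $c_0\,(8,3;7)$,\quad $h_1c_0\,(9,4;7)$,\quad $h_1^2c_0\,(10,5;4)$,\\
  & $h_1^ic_0\,(8+i,3+i;3)$ for $i\geq3$\\[3pt]
4 & $h_0^i\cdot\tau^4h_0\,(0,i+1;1)$,\quad $h_2\cdot\tau^2h_2\,(6,2;4)$,\quad
    $\tau h_1\cdot h_3\,(8,2;2)$,\\
  & $\tau h_1\cdot h_1h_3\,(9,3;2)$,\quad $\tau c_0\,(8,3;3)$,\quad
    $h_1\cdot\tau c_0\,(9,4;2)$\\
\bottomrule
\end{tabular}
\end{table}

\begin{table}[ht]
\caption{A basis for $\Ext_\C$ in positive stems}\label{tab:C}
\begin{tabular}{cl}
\toprule
$s-w$ & classes\\
\midrule
0 & $h_1^i\,(i,i)$ for $i\geq1$\\[3pt]
2 & $\tau^2h_1\,(1,1)$,\quad $\tau^2h_1^2\,(2,2)$,\quad
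    $\tau h_0^ih_2\,(3,i+1)$ for $i\leq2$,\quad $h_2^2\,(6,2)$\\[3pt]
3 & $\tau^3h_1\,(1,1)$,\quad $\tau^3h_1^2\,(2,2)$,\quad
    $\tau^2h_0^ih_2\,(3,i+1)$ for $i\leq2$,\quad $\tau h_2^2\,(6,2)$,\\
  & $h_0^ih_3\,(7,i+1)$ for $i\leq3$,\quad $h_1h_3\,(8,2)$,\quad
    $h_1^2h_3\,(9,3)$,\\
  & $h_1^ic_0\,(8+i,3+i)$\\
\bottomrule
\end{tabular}
\end{table}

\begin{table}[ht]
\caption{Lifting the relations to $\Z[1/2]$}\label{tab:relations}
\begin{tabular}{lccl}
\toprule
element & stem & filtration & classes in $u\Ext_\C$, with filtration\\
\midrule
$\eta a-\rho^2b$ & 4 & & none\\
$\omega^3a-\rho^6\eta e$ & 3 & & none\\
$\rho^6b$ & 0 & $\geq2$ & $u\tau^3h_1\,(1)$\\
$\eta b-\rho e$ & 7 & $\geq4$ & $uh_1h_3\,(2)$, $uc_0\,(3)$\\
$\omega^4\sigma-\rho^3\eta^2e$ & 7 & $\geq5$ & $uh_1h_3\,(2)$, $uc_0\,(3)$\\
$\omega e$ & 8 & $\geq5$ & $uh_1^2h_3\,(3)$, $uh_1c_0\,(4)$\\
$\omega b$ & 6 & $\geq4$ & $uh_0^ih_3\,(i+1)$ for $i\leq3$\\
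$\eta^3\sigma-\eta^2e$ & 10 & & $uh_1^3c_0\,(6)$\\
\bottomrule
\end{tabular}
\end{table}

\clearpage

\end{document}
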